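# Hilbert's fifth problem without local compactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize Lie groups modelled on Hilbert spaces among all topological groups. They are exactly the groups that have a minimal (weak Gleason) metric and are locally bi-Lipschitz equivalent to a Hilbert space in that metric. The same holds for superreflexive model spaces. No differentiability is assumed. We also give a metric characterization of all Banach–Lie groups. It rests on a sharp form of the Polymath theorem on homogeneous length functions: a group with a length function satisfying $|g^n|\ge cn|g|$ is abelian if $c>1/2$, and can be free of rank two if $c=1/2$.

## 1. Introduction

A *length function* on a group $G$ is a map $|\cdot|:G\to[0,\infty)$ that vanishes exactly at $1$ and satisfies $|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$. It corresponds to the left-invariant metric $d(g,h)=|g^{-1}h|$. A *metric on a topological group* will always be left-invariant and induce the topology. We write $B(t)=\{g:|g|\le t\}$ and $[g,h]=ghg^{-1}h^{-1}$.

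Polymath [14] proved that if $|g^n|=n|g|$ for all $g$ and $n\geq 1$, then $G$ is an additive subgroup of a Banach space. Thus a condition on the powers of single elements produces a linear structure. We study when the local, approximate version of this condition produces a Lie structure.

A length function has the *escape property with constant $K\ge1$* if, for some $r>0$,

$$n|g|\le K|g^n|\qquad\text{whenever } n\ge 1 \text{ and } n|g|\le r. \tag{Esc}$$

The property is *global* if we can take $r=\infty$. A metric with the escape property is called *weak Gleason*. It is called *Gleason* if in addition, for some $C$,

$$|[g,h]|\le C|g||h|\qquad\text{for all } g,h \text{ near } 1. \tag{Com}$$

Rosendal [15, Theorem 2] proved that a metric on a topological group satisfies (Esc) for some $K$ if and only if it is *minimal*, meaning that near $1$ it is bounded by a multiple of any other metric on the group. Any two minimal metrics are therefore locally bi-Lipschitz equivalent. They define the intrinsic local Lipschitz geometry of the topological group [15, 16].

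### Previous results

*Locally compact groups.* In the solution of Hilbert's fifth problem by Gleason, Montgomery, Zippin and Yamabe, one shows that a weak Gleason metric on a locally compact group is Gleason, and then that the group is Lie; see [17]. The first step uses Haar measure and the second uses compactness.

*Groups with some differentiability.* Birkhoff [5] proved that a local group in a Banach space is analytic if its multiplication is strongly differentiable at the identity; see also [12]. By work of Birkhoff and Enflo [8], smooth translations on one side and locally uniformly continuous multiplication also suffice. This is what is currently described as the solution of Hilbert's fifth problem in infinite dimensions [2, §2].

*Groups with no differentiability.* Enflo [9] showed that certain *commutative* uniform groups, modelled on Banach spaces of roundness greater than one, are Banach spaces; see [4, Chapter 17]. For general groups, consider the condition

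> **(SR)** For every neighbourhood $W$ of $1$, the set $\{g^2:g\in W\}$ is dense in a neighbourhood of $1$.

Extending work of Chevalley and Enflo, Rosendal [15] proved that in a group with a complete minimal metric and (SR), every element near $1$ lies on a one-parameter subgroup. This does not provide a Lie algebra or a smooth structure. In the other direction, Ando, Doucha and Matsuzawa [1] proved that connected Banach–Lie groups have minimal metrics.

### New results

A Banach space is *superreflexive* if it has an equivalent uniformly convex norm. Examples are Hilbert spaces, and the $L^p$ spaces and Schatten classes with $1<p<\infty$. A metric on $G$ is *locally quasiconvex* if, for some $\Lambda$, every $g$ near $1$ is joined to $1$ by a path of length at most $\Lambda|g|$.

**Theorem A.** *For a topological group $G$ the following are equivalent.*

1. *$G$ is an analytic Lie group modelled on a superreflexive Banach space.*
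2. *$G$ has a minimal metric in which some neighbourhood of $1$ is bi-Lipschitz homeomorphic to an open subset of a superreflexive Banach space.*
3. *$G$ has a complete, locally quasiconvex minimal metric in which some neighbourhood of $1$ has a bi-Lipschitz embedding into a superreflexive Banach space.*

*The same holds with "Hilbert space" in place of "superreflexive Banach space" throughout.*

Conditions (2) and (3) depend only on the topological group. They assume no differentiability, commutativity or existence of roots, and they place no restriction on $K$.

For arbitrary model spaces we obtain a characterization with no chart at all.

**Theorem B.** *A topological group is a Banach–Lie group if and only if it satisfies (SR) and has a complete metric with the escape property for some $K<2$.*

The constant $2$ comes from the following sharp theorem. The Polymath theorem for length functions is the case $K=1$ of part (a).

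**Theorem C.**

* *(a) A group with the global escape property for some $K<2$ is abelian. It has an injective homomorphism $\phi$ into a Banach space with $|g|/K\le\|\phi(g)\|\le|g|$.*
* *(b) On any group, the escape property with $K<2$ implies (Com).*
* *(c) Both statements fail for $K=2$. The free group of rank two has a length function with the global escape property for $K=2$. There is a Polish group with a complete, geodesic, bi-invariant metric that has the global escape property for $K=2$ and violates (Com).*

Thus, without local compactness, "weak Gleason implies Gleason" holds precisely for the constants $K<2$. The examples in (c) lack square roots, and we do not know whether the restriction $K<2$ is needed in Theorem B.

Sections 2 and 3 give two criteria for a group with the global escape property to be abelian. We apply them to the tangent groups of $G$ at the identity. Section 4 shows that commutativity of all tangent groups implies the quantitative estimate (Com); this replaces the use of Haar measure. Section 5 constructs the Lie structure, Section 6 assembles the proofs, and Section 7 gives the examples.

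## 2. The global escape property

Let $\Gamma$ have the global escape property with constant $K$. Put

$$s(g)=\lim_{n\to\infty}\frac{|g^n|}{n},\qquad |g|_*=\sup_{w\in\Gamma}|wgw^{-1}|.$$

The limit exists by subadditivity. The function $s$ is conjugation invariant, and $s(g^n)=|n|s(g)$ for $n\in\mathbb Z$. By (Esc), $|wgw^{-1}|\le Ks(wgw^{-1})=Ks(g)$. Hence $|\cdot|_*$ is a conjugation-invariant length function and

$$s(g)\le|g|\le|g|_*\le Ks(g). \tag{2.1}$$

The next lemma is a quantitative form of Gleason's argument for the uniqueness of square roots [11], which is also used in [9, 15]. For $K=1$ it is a special case of the splitting lemma of [14].

**Lemma 2.1.** *For all $g,h\in\Gamma$,*

$$s(g^{-1}h)\le \tfrac K2\, s(g^{-2}h^2).$$

*In particular, $d(g,h)\le\frac{K^2}{2}d(g^2,h^2)$.*

*Proof.* Put $u=g^{-1}h$ and $v=g^{-1}ug$, so that $vu=g^{-2}h^2$. The identity $v^nu^n=v(v^{n-1}u^{n-1})v^{-1}\cdot vu$ gives $|v^nu^n|_*\le n|vu|_*$. Moreover, $u^nv^{-n}=(u^ng^{-1}u^{-n})g$ has $|\cdot|_*$-length at most $2|g|_*$. Therefore

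$$|u^{2n}|=|u^nv^{-n}\cdot v^nu^n|\le2|g|_*+n|g^{-2}h^2|_*.$$

Divide by $2n$, let $n\to\infty$, and apply (2.1). ∎

**Lemma 2.2.** *If $\Gamma$ is abelian, it is an additive subgroup of a real Banach space $V$ in which $\|g\|=s(g)$. Every Lipschitz endomorphism of $\Gamma$ extends uniquely to a bounded linear operator on $V$.*

*Proof.* Since $(gh)^n=g^nh^n$, the function $s$ is subadditive. By (2.1) it is positive away from $1$, so $\Gamma$ is torsion-free. The formula $\|g\otimes\frac1n\|=s(g)/n$ defines a norm on the rational vector space $\Gamma\otimes\mathbb Q$. Let $V$ be its completion. Endomorphisms extend first by rational linearity and then by continuity. ∎

**Proof of Theorem C(a).** Let $h=wgw^{-1}$. For every $m$, the element $g^{-m}h^m=(g^{-m}wg^m)w^{-1}$ has $|\cdot|_*$-length at most $2|w|_*$. Iterating Lemma 2.1 gives

$$s(g^{-1}h)\le(K/2)^k\,s\big(g^{-2^k}h^{2^k}\big)\le 2(K/2)^k|w|_*\longrightarrow0.$$

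So $g=h$, and the group is abelian. Lemma 2.2 and (2.1) give $\phi$. ∎

## 3. Uniform convexity forces commutativity

We use Pisier's renorming theorem [13]: every superreflexive space has an equivalent norm such that, for some $q\ge2$ and $c>0$,

$$\|a+b\|^q+c\|a-b\|^q\le2^{q-1}\big(\|a\|^q+\|b\|^q\big)\qquad\text{for all }a,b. \tag{3.1}$$

For a Hilbert space this is the parallelogram law. Inequality (3.1) implies uniform convexity and passes to ultrapowers, so ultrapowers of superreflexive spaces are superreflexive.

**Proposition 3.1.** *Let $\Gamma$ have the global escape property with any constant. Suppose that $\Gamma$ has a bi-Lipschitz embedding into a superreflexive space $X$. Suppose also that, for some $\Lambda$,*

> **(Q)** *for every $g\in\Gamma$ and $n\ge1$ one can write $g=x_1\cdots x_n$ with all $|x_i|\le\Lambda|g|/n$.*

*Then $\Gamma$ is abelian, and the squares are dense in $\Gamma$.*

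*Proof.* We construct an equivalent length function that is exactly homogeneous. The hypotheses are preserved, with different constants, when $|\cdot|$ is replaced by $|\cdot|_*$. So we may assume that $d$ is bi-invariant. We may also assume that $X$ satisfies (3.1) and that the embedding $\varphi$ satisfies

$$d(x,y)\le\|\varphi(x)-\varphi(y)\|\le D\,d(x,y).$$

**Step 1: a uniformly convex length function.** Put

$$\nu(g)=\sup_{p,w\in\Gamma}\|\varphi(pgw)-\varphi(pw)\|.$$

This is a conjugation-invariant length function with $|g|\le\nu(g)\le D|g|$. We claim that

$$\nu(xy)^q+c\,d(x,y)^q\le2^{q-1}\big(\nu(x)^q+\nu(y)^q\big). \tag{3.2}$$

As in Enflo's roundness arguments [9], we use the quadrilateral $1,x,xy,y$. Fix $p,w$ and set

$$P=\varphi(pw),\quad P'=\varphi(pxyw),\quad M=\varphi(pxw),\quad M'=\varphi(pyw).$$

The vectors $M-P$ and $P'-M'$ have norm at most $\nu(x)$. The vectors $P'-M$ and $M'-P$ have norm at most $\nu(y)$. Since $\|M-M'\|\ge d(x,y)$, at least one $N\in\{M,M'\}$ satisfies $\|2N-P-P'\|\ge d(x,y)$. Apply (3.1) with $a=N-P$ and $b=P'-N$, and take the supremum over $p,w$. This proves (3.2).

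**Step 2: energy.** Define

$$E_n(g)=\inf\Big\{n^{q-1}\sum_{i=1}^n\nu(x_i)^q:\ g=x_1\cdots x_n\Big\}.$$

Hölder's inequality and (Q) give $\nu(g)^q\le E_n(g)\le(D\Lambda|g|)^q$. Grouping factors into blocks gives $E_m\le E_{mj}$. Adding trivial factors gives $E_{n'}\le(n'/n)^{q-1}E_n$ for $n'\ge n$. Taking $n'=m\lceil n/m\rceil$, we find $E_m\le\liminf_nE_n$. Hence we can define $\mu(g)\geq 0$ by

$$\mu(g)^q=\lim_nE_n(g)=\sup_nE_n(g).$$

The function $\mu$ is symmetric and equivalent to $|\cdot|$. Concatenating factorizations gives

$$E_{m+n}(gh)\le(m+n)^{q-1}\big(m^{1-q}\mu(g)^q+n^{1-q}\mu(h)^q\big).$$

For $g,h\ne1$, let $m,n\to\infty$ with $m/n\to\mu(g)/\mu(h)$. This gives $\mu(gh)\le\mu(g)+\mu(h)$, so $\mu$ is a length function.

**Step 3: almost minimizing factorizations are almost powers.** Fix $g$. For each $n$, choose $g=x_1\cdots x_{2n}$ with

$$(2n)^{q-1}\sum_i\nu(x_i)^q\le\mu(g)^q+1/n.$$

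Place $1,\dots,2n$ in order at the vertices of a regular polygon. Let $\pi$ be a perfect matching of these vertices by noncrossing chords. Then $g$ is a product, in some order, of conjugates of the $n$ elements $x_ix_j$ with $\{i<j\}\in\pi$. Indeed, some pair of $\pi$ has the form $\{i,i+1\}$. We remove it using

$$a\,x_ix_{i+1}\,b=(a\,x_ix_{i+1}\,a^{-1})\,ab$$

and continue by induction. Since $\nu$ is conjugation invariant, (3.2) gives

$$E_n(g)\le n^{q-1}\sum_{\{i<j\}\in\pi}\nu(x_ix_j)^q\le\mu(g)^q+\frac1n-c\,n^{q-1}\sum_{\{i<j\}\in\pi}d(x_i,x_j)^q.$$

Define $\eta_n>0$ by $c\eta_n^q=\mu(g)^q+1/n-E_n(g)$, so that $\eta_n\to0$. By Hölder's inequality, the average of $d(x_i,x_j)$ over the pairs of $\pi$ is at most $\eta_n/n$.

For each odd residue $k$ modulo $2n$, the pairs with $i+j\equiv k$ form a perfect matching by parallel chords. Every pair of opposite parity belongs to exactly one of these $n$ matchings. So the average of $d(x_i,x_j)$ over all pairs of opposite parity is at most $\eta_n/n$. By the triangle inequality, its average over all ordered pairs $(i,j)$ is at most $2\eta_n/n$.

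Consequently one of the factors, which we call $z_n$, satisfies $\sum_id(x_i,z_n)\le4\eta_n$. By bi-invariance and Hölder's inequality,

$$d(g,z_n^{2n})\le4\eta_n,\qquad 2n\,\nu(z_n)\le\sum_i\nu(x_i)+4D\eta_n\le\mu(g)+o(1). \tag{3.3}$$

In particular, the squares are dense.

**Step 4: homogeneity.** Apply Step 3 to $g=f^2$. By (3.3) and Lemma 2.1, the elements $e_n=z_n^{-n}f$ tend to $1$. Fix $m$, let $n$ be a multiple of $m$, and put $y=z_n^{n/m}$. The factorization $f=y^{m-1}(ye_n)$ gives

$$E_m(f)^{1/q}\le n\,\nu(z_n)+m\,\nu(e_n).$$

Letting $n\to\infty$ and then $m\to\infty$, we obtain $2\mu(f)\le\mu(f^2)$. Hence $\mu(f^{2^k})=2^k\mu(f)$ for all $f$ and $k$. For $n\le2^k$ it follows that

$$\mu(f^n)\ge\mu(f^{2^k})-(2^k-n)\mu(f)=n\mu(f).$$

So $\mu$ is homogeneous, and $\Gamma$ is abelian by Theorem C(a) with $K=1$. ∎

## 4. From tangent groups to the commutator estimate

In this section $G$ has the escape property with any constant $K$ and a finite radius $r$. Put

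$$r_0=\frac r{8K},\qquad L=3K,\qquad A=L+1.$$

The following fact is known; see [15].

**Lemma 4.1.** *If $|w|\le r_0$, then $|wgw^{-1}|\le L|g|$ for all $g\in G$.*

*Proof.* This is clear if $g=1$ or $|g|\ge r_0$. Otherwise put $h=wgw^{-1}$ and choose $n$ with $r/2\le n|h|\le r$. Then

$$n|h|\le K|wg^nw^{-1}|\le Kn|g|+r/4\le Kn|g|+n|h|/2,$$

so $|h|\le 2K|g|$. ∎

Thus right multiplication by an element of $B(r_0)$ is $L$-Lipschitz, and

$$|[g,h]|\le A\min(|g|,|h|)\qquad\text{for } g,h\in B(r_0). \tag{4.1}$$

Replacing one factor at a time also gives

$$d(x_1\cdots x_n,\,y_1\cdots y_n)\le L\sum_id(x_i,y_i)\qquad\text{if }\sum_i|y_i|\le r_0. \tag{4.2}$$

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$, and let $t_j\to0$ be positive numbers. The sequences $(g_j)$ with $\sup_j|g_j|/t_j<\infty$ form a group. By Lemma 4.1, those with $\lim_\omega|g_j|/t_j=0$ form a normal subgroup. We call the quotient, with the length function $\lim_\omega|g_j|/t_j$, a *tangent group* of $G$. It has the global escape property with the same constant $K$, because for each fixed $n$ we eventually have $n|g_j|\le r$.

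**Proposition 4.2.** *If every tangent group of $G$ is abelian, then $G$ satisfies (Com).*

*Proof.* Define the nondecreasing function

$$\beta(t)=\sup\left\{\frac{|[g,h]|}{\max(|g|,|h|)}:\ g,h\in B(t)\setminus\{1\}\right\},$$

with $\sup\emptyset=0$. Then $\beta(t)\to0$ as $t\to0$. Otherwise there would be pairs $g_j,h_j\to1$ giving noncommuting elements of the tangent group with $t_j=\max(|g_j|,|h_j|)$. We may assume $\beta(t)>0$ for all $t>0$, since otherwise (Com) is trivial.

**Step 1: changing scale in one variable.** Suppose that $|w|\le r_0$, $\tau\ge A|u|$, $n=2^k$ and $2n\tau\le r_0$. We claim that

$$|[w,u]|\le\frac Kn\,|[w,u^n]|+KL^3\tau\sum_{0\le i<k}\beta(2^i\tau). \tag{4.3}$$

Put $v=[w,u]$, so that $|u|,|v|\le\tau$. For $x=v^{2^i}$ and $y=u^{2^i}$ with $i<k$, we have

$$d\big((xy)^2,x^2y^2\big)=\big|y^{-1}[x^{-1},y^{-1}]y\big|\le L\,2^i\tau\,\beta(2^i\tau).$$

By (4.2), the elements $P_i=(v^{2^i}u^{2^i})^{2^{k-i}}$ therefore satisfy $d(P_i,P_{i+1})\le L^2n\tau\beta(2^i\tau)$. Now $P_0=wu^nw^{-1}=[w,u^n]u^n$ and $P_k=v^nu^n$. Summing over $i$ and multiplying on the right by $u^{-n}$ gives

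$$|v^n|\le|[w,u^n]|+L^3n\tau\sum_{0\le i<k}\beta(2^i\tau).$$

Applying (Esc) to $v$ proves (4.3).

**Step 2: $\beta$ decays like a power.** Fix an integer $m\ge4K$. In this step, implied constants depend only on $K$ and $m$. Let $T$ be small and put $b=\beta(T)$. Take $g,h\ne1$ with $t=\max(|g|,|h|)\le T/(2m)$. Put $u=[g,h]$, so that $|u|\le bt$.

Set $\tau=Abt$ and choose $n=2^k$ with $t/2<n\tau\le t$. Then $1/n<2Ab$ and $k\le\log_2(1/b)$. For $|w|\le2mt$, the definition of $b$ gives $|[w,u^{-n}]|\le2mbt$. So (4.3), applied to $u^{-1}$, gives

$$d(wuw^{-1},u)=|[w,u^{-1}]|=O\big(b^2t+b^2t\log(1/b)\big)=O(b^{3/2}t).$$

The identities

$$[xy,h]=x[y,h]x^{-1}\,[x,h],\qquad [g,xy]=[g,x]\,x[g,y]x^{-1} \tag{4.4}$$

show that $[g^m,h^m]$ is a product of the $m^2$ conjugates of $u$ by the elements $g^ih^j$ with $0\le i,j<m$. By (Esc) and (4.2),

$$m^2|u|\le K|u^{m^2}|\le K|[g^m,h^m]|+O(b^{3/2}t)\le Kmbt+O(b^{3/2}t).$$

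Thus $|u|/t\le b/4+O(b^{3/2})$, which is at most $b/2$ when $T$ is small. We have shown that $\beta(T/2m)\le\beta(T)/2$ for all small $T$. Hence $\beta(t)=O(t^\alpha)$ as $t\to0$, for some $\alpha>0$.

**Step 3: small conjugations are close to the identity.** Let $\rho$ be small, $|w|\le r_0$ and $0<A|u|\le\rho$. Apply (4.3) with $\tau=A|u|$ and $\rho/2<n\tau\le\rho$. By (4.1) we have $|[w,u^n]|\le A|w|$, and by Step 2 the sum in (4.3) is $O(\rho^\alpha)$. Hence

$$|[w,u]|\le C'\big(|w|/\rho+\rho^\alpha\big)|u|,$$

with $C'$ independent of $w,u,\rho$. Choosing first $\rho$ and then $t_0\le r_0/A$ small enough, we obtain

$$|[w,u]|\le\frac{|u|}{2KL}\qquad\text{for all }w,u\in B(At_0). \tag{4.5}$$

**Step 4: conclusion.** Let $g,h\in B(t_0)$ with $g\ne1$, and put $u=[g,h]$. Choose $n$ with $t_0/2\le n|g|\le t_0$. Then $n|u|\le At_0\le r_0$. By (4.4), $[g^n,h]$ is a product of the elements $g^iug^{-i}$ with $0\le i<n$. So (4.2) and (4.5) give $d([g^n,h],u^n)\le n|u|/(2K)$. Therefore

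$$\frac{n|u|}K\le|u^n|\le A|h|+\frac{n|u|}{2K}.$$

It follows that $|u|\le2KA|h|/n\le(4KA/t_0)\,|g||h|$. ∎

## 5. From the commutator estimate to a Lie structure

This section follows the classical plan of constructing canonical coordinates [5, 17]. Completeness and approximate square roots take the place of compactness.

**Proposition 5.1.** *Let $G$ be a topological group with a complete metric satisfying (Esc), (Com) and*

> **(R)** *for every $g$ near $1$ there is $y$ with $|y|\le K|g|$ and $d(y^2,g)\le|g|/4$.*

*Then $G$ is an analytic Banach–Lie group, and it has a bi-Lipschitz chart at $1$.*

*Proof.* Implied constants depend only on $(G,d)$. "Small" means smaller than a positive constant depending only on $(G,d)$.

**Step 1: roots.** In a product of small total length, exchanging adjacent factors $x,y$ moves the product by $O(|x||y|)$, by (Com) and (4.2). So if $n|x|$ and $n|y|$ are small, then

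$$d\big((xy)^n,x^ny^n\big)=O(n^2|x||y|). \tag{5.1}$$

Writing $y=xu$, we deduce under the same assumption that

$$d(x^n,y^n)\ge|u^n|-O(n^2|x||u|)\ge\frac n{2K}\,d(x,y). \tag{5.2}$$

Let $g$ be small. Starting from $h_0=1$, put $e_i=h_i^{-2}g$, choose $y_i$ by applying (R) to $e_i$, and put $h_{i+1}=h_iy_i$. By (5.1),

$$|e_{i+1}|=d\big((h_iy_i)^2,h_i^2e_i\big)\le O(|h_i||e_i|)+|e_i|/4.$$

Induction gives $|e_i|\le2^{-i}|g|$ and $|h_i|\le2K|g|$. The sequence $(h_i)$ is Cauchy, and its limit is a square root of $g$ of length at most $2K|g|$.

Repeating this construction gives elements $g_0=g,g_1,g_2,\dots$ with $g_{j+1}^2=g_j$ and

$$|g|\le2^j|g_j|\le K|g|. \tag{5.3}$$

Indeed, (5.3) for $j$ gives $2^{j+1}|g_{j+1}|\le4K^2|g|\le r$, and then (Esc) gives (5.3) for $j+1$. From now on the subscript $j$ denotes this root.

By (5.2), $g_j$ is the only $2^j$-th root $x$ of $g$ for which $2^j|x|$ is small. Hence $(g^m)_j=g_j^m$ when $m\in\mathbb Z$ and $|m||g|$ is small. Likewise $(wgw^{-1})_j=wg_jw^{-1}$ for small $w,g$. Finally, (5.1)–(5.3) give, for small $g,h$,

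$$2^jd\big(g_jh_j,(gh)_j\big)\le2K\,d\big((g_jh_j)^{2^j},gh\big)=O(|g||h|).$$

**Step 2: the logarithm.** Let $\Gamma$ be the tangent group with $t_j=2^{-j}$. It is abelian by (Com), so it lies in the Banach space $V$ of Lemma 2.2. For small $g$, let $\log g\in V$ be the class of the sequence $(g_j)$. Step 1 gives

$$|g|/K\le\|\log g\|\le K|g|,\qquad \log(gh)=\log g+\log h+O(|g||h|). \tag{5.4}$$

It also gives $\log(g^m)=m\log g$ when $|m||g|$ is small. Applying (5.4) to $g$ and $g^{-1}h$ shows that $\log$ is bi-Lipschitz on a small ball $B=B(\rho)$.

Let $S=\bigcup_{k\ge0}2^k\log B$, and let $\mathfrak g$ be the closure of $S$ in $V$. We have $\log g=2^j\log g_j$, with $g_j\in B$ for large $j$. So $S$ is closed under halving, and any two elements of $S$ can be written with the same exponent $k$. The set $S$ is symmetric, and by (5.4),

$$\log g+\log h=\lim_j2^j\log(g_jh_j).$$

Thus $\mathfrak g$ is a closed additive subgroup that is stable under halving. It is therefore a closed linear subspace.

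If $x=2^k\log g\in S$ and $\|x\|\le\rho/K$, then $2^k|g|\le\rho$, so $x=\log(g^{2^k})\in\log B$. The set $\log B$ is complete, hence closed. It therefore contains a ball about $0$ in $\mathfrak g$.

So $\log$ is a bi-Lipschitz chart at $1$ with values in $\mathfrak g$. Call its inverse $\exp$. For small $x$ and $s,t\in[-1,1]$,

$$\exp(sx)\exp(tx)=\exp((s+t)x).$$

This holds for dyadic $s,t$ by the formula for $\log(g^m)$, and in general by continuity.

**Step 3: the adjoint representation.** Let $w\in G$. The metric $d$ is minimal, so comparison with the metric $d(w^{-1}gw,w^{-1}hw)$ shows that conjugation by $w$ is Lipschitz near $1$. Conjugation by $w$ therefore induces a Lipschitz automorphism of $\Gamma$, and hence a bounded operator $\operatorname{Ad}w$ on $V$. The map $\operatorname{Ad}$ is a homomorphism. By uniqueness of roots,

$$\log(wgw^{-1})=(\operatorname{Ad}w)\log g \tag{5.5}$$

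for $g$ in a neighbourhood of $1$. This neighbourhood can be chosen uniformly for small $w$. In particular $\operatorname{Ad}w$ preserves $\mathfrak g$, and we restrict it to $\mathfrak g$.

By (Com), $\|\operatorname{Ad}w-I\|=O(|w|)$ for small $w$. So $\operatorname{Ad}$ is Lipschitz near $1$ in the operator norm. For $x\in\mathfrak g$, the map $t\mapsto\operatorname{Ad}\exp(tx)$ is then a norm-continuous local one-parameter group. It thus equals $e^{t\operatorname{ad}x}$ for a bounded operator $\operatorname{ad}x$ of norm $O(\|x\|)$.

The map $\operatorname{ad}$ commutes with real scalars by definition. It is additive because, by (5.4),

$$d\big(\exp(t(x+y)),\,\exp(tx)\exp(ty)\big)=O(t^2\|x\|\|y\|)\qquad\text{as } t\to0.$$

So $\operatorname{ad}$ is a bounded linear map. Consequently

$$\Psi(x)=\int_0^1e^{-t\operatorname{ad}x}\,dt$$

is given by a convergent power series in $x$, and it is invertible for small $x$.

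**Step 4: analyticity.** We claim that for small $x,v\in\mathfrak g$,

$$\log\big(\exp(-x)\exp(x+v)\big)=\Psi(x)v+O(\|v\|^2). \tag{5.6}$$

Put $p=\exp(x/n)$ and $u=p^{-1}\exp((x+v)/n)$. Then $|u|=O(\|v\|/n)$, and (5.4) gives $\log u=v/n+O(\|x\|\|v\|/n^2)$. We have

$$\exp(-x)\exp(x+v)=p^{-n}(pu)^n=\big(p^{-(n-1)}up^{n-1}\big)\cdots\big(p^{-1}up\big)\,u.$$

Each of the $n$ factors has length $O(\|v\|/n)$. By (5.4) and (5.5), the logarithm of the product is

$$\sum_{i=0}^{n-1}e^{-(i/n)\operatorname{ad}x}\log u+O(\|v\|^2),$$

with an error bound independent of $n$. Letting $n\to\infty$ proves (5.6).

Write $x*y=\log(\exp x\exp y)$. Take $v=\Psi(x)^{-1}y$ in (5.6). By left invariance, $d(\exp(x+v),\exp x\exp y)=O(\|y\|^2)$, that is,

$$x*y=x+\Psi(x)^{-1}y+O(\|y\|^2).$$

The curve $z(t)=x*(ty)$ satisfies $z(t+h)=z(t)*(hy)$. It is therefore differentiable, and it solves

$$z'(t)=\Psi(z(t))^{-1}y,\qquad z(0)=x.$$

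The right side is analytic in $(z,y)$. By analytic dependence of solutions on initial values and parameters, $x*y=z(1)$ is analytic near $(0,0)$.

In the chart, inversion is $x\mapsto-x$, and every inner automorphism is linear near $0$ by (5.5). Hence the left translates of the chart make $G$ an analytic Lie group [6, Chapter III, §1.9, Proposition 18]. ∎

## 6. Proofs of the main theorems

**Proof of Theorem C(b).** Every tangent group has the global escape property with $K<2$, so it is abelian by Theorem C(a). Proposition 4.2 gives (Com). ∎

For the easy directions of Theorems A and B we use the exponential length, as in [1].

**Lemma 6.1.** *Every Banach–Lie group has a complete metric with the escape property for some $K<2$, in which the exponential map is bi-Lipschitz near $0$.*

*Proof.* In exponential coordinates, $\|x*y-x-y\|\le C\|x\|\|y\|$ near $0$. Choose $\rho$ small, with $\kappa=1+2C\rho<2$, and define

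$$|g|=\min\Big\{\rho,\ \inf\Big\{\sum_i\|x_i\|:\ g=\exp x_1\cdots\exp x_m\Big\}\Big\},$$

where $\inf\emptyset=\infty$. If $\sum_i\|x_i\|\le\rho$, induction on $m$ shows that the product equals $\exp z$ with $\|z\|\le\kappa\sum_i\|x_i\|$. Since $\exp$ is injective near $0$, it follows that

$$\|x\|/\kappa\le|\exp x|\le\|x\|\qquad\text{for }\|x\|\le\rho.$$

It also follows that each $g$ with $|g|<\rho$ equals $\exp x$ with $\|x\|\le\kappa|g|$. So $|\cdot|$ is a length function inducing the topology. If $n|g|\le\rho/2$, then $n|g|\le\|nx\|\le\kappa|g^n|$, which is (Esc).

For small $x,y$, write $y=x*w$. Then $\|y-x-w\|\le C\|x\|\|w\|$, so $\exp$ is bi-Lipschitz near $0$. Hence a small closed ball is complete. By left invariance, the metric is complete. ∎

**Proof of Theorem B.** A Banach–Lie group satisfies (SR) because $\exp x=\exp(x/2)^2$. Lemma 6.1 provides the metric.

Conversely, assume (SR) and let $d$ be a complete metric with the escape property for some $K<2$. Theorem C(b) gives (Com). For $g\ne1$ near $1$, (SR) gives $y\in B(r/2)$ with $d(y^2,g)\le|g|/4$. By (Esc), $2|y|\le K|y^2|\le2K|g|$. So (R) holds, and Proposition 5.1 applies. ∎

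**Proof of Theorem A.** Lemma 6.1 gives (1)⇒(2).

Assume (2). A small closed ball is complete, so the metric is complete by left invariance. Pulling back line segments shows that it is locally quasiconvex. This gives (3).

Now assume (3). Let $\varphi$ be a bi-Lipschitz embedding of a neighbourhood of $1$ into a superreflexive space $X$, with $\varphi(1)=0$. Let $\Gamma$ be a tangent group with scales $t_j$. The map $(g_j)\mapsto(\varphi(g_j)/t_j)$, defined using all large $j$, is a bi-Lipschitz embedding of $\Gamma$ into an ultrapower of $X$. Cutting paths from $1$ to $g_j$ into $n$ pieces of equal length shows that $\Gamma$ satisfies (Q). By Proposition 3.1, $\Gamma$ is abelian and its squares are dense. Proposition 4.2 now gives (Com).

Suppose that (R) fails for each term of a sequence $g_j\to1$. Then $g_j\neq1$. In the tangent group with $t_j=|g_j|$, the class $\gamma$ of $(g_j)$ has length $1$. Choose $y=(y_j)$ in this group with $d(y^2,\gamma)<1/4$. Then $|y|\le\frac K2|y^2|<K$. For $\omega$-almost every $j$, the element $y_j$ satisfies (R) for $g_j$, a contradiction.

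By Proposition 5.1, $G$ is a Banach–Lie group, and a ball in its model space $\mathfrak g$ has a bi-Lipschitz embedding into $X$.

It remains to identify $\mathfrak g$. A Lipschitz map from a finite-dimensional ball into a reflexive space is differentiable almost everywhere [4, Chapter 6]. Taking derivatives, we see that the finite-dimensional subspaces of $\mathfrak g$ embed linearly into $X$ with uniform upper and lower bounds. An ultralimit over the directed set of these subspaces embeds $\mathfrak g$ isomorphically into an ultrapower of $X$. So $\mathfrak g$ is superreflexive, and it is isomorphic to a Hilbert space if $X$ is a Hilbert space. ∎

## 7. Sharpness

**Proof of Theorem C(c).** Let $F$ be a free group of rank two and put $P=[F,F]$. For $g\in P$, let $\operatorname{scl}(g)$ be its stable commutator length in $F$. This invariant also appears in [14, §4.2]. It is conjugation invariant and satisfies $\operatorname{scl}(g^n)=|n|\operatorname{scl}(g)$. We use two further known facts:

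* $\operatorname{scl}(gh)\le\operatorname{scl}(g)+\operatorname{scl}(h)+\frac12$, an immediate consequence of Bavard duality [3].
* $\operatorname{scl}(g)\ge\frac12$ for every $g\in P\setminus\{1\}$, by Duncan and Howie [7].

Put $|1|=0$, and $|g|=1+2\operatorname{scl}(g)$ for $g\ne1$. By the first fact, this is a conjugation-invariant length function on $P$. By the second, $|g|\le4\operatorname{scl}(g)$. Therefore

$$|g^n|\ge2n\operatorname{scl}(g)\ge\tfrac12\,n|g|.$$

This is the global escape property with $K=2$. The group $P$ is free and nonabelian, so restricting to a free subgroup of rank two gives the first example.

Next let $G=L^1([0,1];P)$. This is the group of measurable maps $f:[0,1]\to P$, modulo null sets, for which

$$|f|=\int_0^1|f(t)|\,dt<\infty.$$

Its metric is bi-invariant, complete and separable, and it has the global escape property with $K=2$. It is geodesic: after reparametrization, the maps equal to $f$ on $[0,t]$ and to $1$ elsewhere form a geodesic from $1$ to $f$.

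Choose noncommuting $a,b\in P$. Let $a_t$ and $b_t$ equal $a$ and $b$ on $[0,t]$, and equal $1$ elsewhere. Then

$$|[a_t,b_t]|=t\,|[a,b]|,\qquad |a_t||b_t|=t^2|a||b|.$$

So (Com) fails as $t\to0$. ∎

Since all minimal metrics are locally bi-Lipschitz equivalent, this Polish group has a minimal metric but no Gleason metric at all.

Two standard examples show the role of the other hypotheses.

**Minimality in Theorem A cannot be replaced by the absence of small subgroups.** Let $\mathbb R$ act on $L^2(\mathbb R)$ by translations $U_t$. Give $L^2(\mathbb R)\rtimes\mathbb R$ the length function $|(f,t)|=\|f\|+|t|$. This is a half-Lie group in the sense of [2, 10]. It is bi-Lipschitz equivalent to a Hilbert space and has no nontrivial bounded subgroup.

The conjugate of $(0,t)$ by $(f,0)$ is $(f-U_tf,t)$. For all $\delta,t>0$ there is $f$ with $\|f\|=\delta$ and $\|f-U_tf\|=\sqrt2\,\delta$. So conjugation is not equicontinuous over any neighbourhood of $1$. By Lemmas 4.1 and 6.1, the group is not Banach–Lie.

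**Neither (SR) in Theorem B nor superreflexivity in Theorem A(3) can be dropped.** The closed subgroup $L^1([0,1];\mathbb Z)$ of $L^1[0,1]$ is complete and geodesic, and its length function is exactly homogeneous. It is not discrete and has no nontrivial one-parameter subgroup. So it is not a Banach–Lie group.

## References

1. H. Ando, M. Doucha and Y. Matsuzawa, *Large scale geometry of Banach–Lie groups*, Trans. Amer. Math. Soc. 375 (2022); arXiv:2011.10376.
2. M. Bauer, P. Harms and P. W. Michor, *Regularity and completeness of half-Lie groups*, arXiv:2302.01631.
3. C. Bavard, *Longueur stable des commutateurs*, Enseign. Math. 37 (1991), 109–150.
4. Y. Benyamini and J. Lindenstrauss, *Geometric Nonlinear Functional Analysis, Vol. 1*, Amer. Math. Soc., 2000.
5. G. Birkhoff, *Analytical groups*, Trans. Amer. Math. Soc. 43 (1938), 61–101.
6. N. Bourbaki, *Lie Groups and Lie Algebras, Chapters 1–3*, Springer, 1989.
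7. A. J. Duncan and J. Howie, *The genus problem for one-relator products of locally indicable groups*, Math. Z. 208 (1991), 225–237.
8. P. Enflo, *Topological groups in which multiplication on one side is differentiable or linear*, Math. Scand. 24 (1969), 195–207.
9. P. Enflo, *Uniform structures and square roots in topological groups I, II*, Israel J. Math. 8 (1970), 230–252 and 253–272.
10. T. Marquis and K.-H. Neeb, *Half-Lie groups*, arXiv:1607.07728.
11. A. M. Gleason, *Square roots in locally Euclidean groups*, Bull. Amer. Math. Soc. 55 (1949), 446–449.
12. J. P. Holmes and M. Anderson, *Differentiable semigroups are Lie groups*, Internat. J. Math. Math. Sci. 18 (1995), 509–530.
13. G. Pisier, *Martingales with values in uniformly convex spaces*, Israel J. Math. 20 (1975), 326–350.
14. D. H. J. Polymath, *Homogeneous length functions on groups*, Algebra Number Theory 12 (2018), 1773–1786.
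15. C. Rosendal, *Lipschitz structure and minimal metrics on topological groups*, Ark. Mat. 56 (2018); arXiv:1611.04057.
16. C. Rosendal, *The geometrisation problem for topological groups*, arXiv:2605.23806.
17. T. Tao, *Hilbert's Fifth Problem and Related Topics*, Grad. Stud. Math. 153, Amer. Math. Soc., 2014.
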